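\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathbb H}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\so}{\mathfrak{so}(n,1)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Two Rigidity Theorems for Convex Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

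\begin{document}

\begin{abstract}
By Cauchy's theorem, a convex polytope cannot be deformed without changing the shape of a face. If only the edge lengths and the flatness of the facets are preserved, some polytopes, such as the cube, do flex. Himmelmann, Schulze and Winter conjectured that generic polytopes of dimension $n\ge3$ do not, and proved this for $n=3$. We prove the conjecture for all $n\ge 3$, in the stronger form that almost every projective image of any given polytope is first-order rigid. Projective maps cannot be replaced by affine ones. We also settle a dual problem, the infinitesimal Stoker conjecture for compact polytopes in hyperbolic $n$-space, for all $n\geq 3$. The first proof uses the Pogorelov map and Izmestiev's theorem on the Hessian of the volume. The second uses a Bochner formula and the regularity of differential forms on convex domains.
\end{abstract}

\maketitle

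\section{Introduction}\label{sec:intro}

\noindent{\bf Background and main result.}
Cauchy proved in 1813 that a convex polyhedron is determined by its combinatorics and the shapes of its faces. The first-order version is due to Dehn \cite{De} and Alexandrov \cite{Al}, and Gluck \cite{Gl} deduced from it that almost all triangulated spheres in $\R^3$ are rigid. For a simplicial polytope, the shapes of the faces amount to the edge lengths. For other polytopes the edge lengths carry less information, and one may ask whether they still prevent deformations.

Let $K\subset\R^n$ be an $n$-dimensional convex polytope with vertices $p_i$. A \emph{first-order flex} of $K$ is a family of velocities $u_i\in\R^n$ such that
\begin{enumerate}[label=(\alph*)]
\item $(u_i-u_j)\cdot(p_i-p_j)=0$ for every edge $p_ip_j$, and
\item for every facet, with normal vector $\nu$, the map $p_i\mapsto\nu\cdot u_i$ on its vertices is the restriction of an affine function.
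\end{enumerate}
Thus the edges keep their lengths and the facets stay flat, to first order. We call $K$ \emph{first-order rigid} if every such flex is an infinitesimal isometry of $\R^n$. In that case every nearby realization of $K$ with the same edge lengths is congruent to $K$. The cube is not rigid, since it can be sheared. Himmelmann, Schulze and Winter showed that in dimension three this behavior is exceptional.

\begin{theorem}[\cite{HSW}]\label{thm:hsw}
A generic realization of a $3$-dimensional convex polytope is first-order rigid.
\end{theorem}

They conjectured that the same holds in every dimension $n\ge3$. One cannot simply apply Theorem \ref{thm:hsw} to the $3$-dimensional faces. By Richter-Gebert's universality theorem \cite{RG}, the combinatorics of a $4$-polytope can force its faces into very special shapes, and its realization space can be singular and reducible. In general, the only deformations of a polytope that one can count on are the projective ones. Our main result is that they suffice.

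\begin{theorem}\label{thm:main}
Let $K$ be an $n$-dimensional convex polytope in $\R^n$, $n\ge3$. There is a nonzero polynomial $\Delta$ on the space of $(n+1)\times(n+1)$ matrices with the following property. If $g\in\GL_{n+1}(\R)$ defines a projective transformation that sends no point of $K$ to infinity, and $\Delta(g)\ne0$, then $g(K)$ is first-order rigid.
\end{theorem}

The question whether a projective perturbation is enough also goes back to \cite{HSW}, and the answer appears to be new even for $n=3$. The theorem fails for affine transformations, because all parallelepipeds flex. It fails for $n=2$, because all convex quadrilaterals flex. The conjecture is an immediate consequence.

\begin{corollary}\label{cor:generic}
Let $\mathcal R$ be the space of convex realizations of a polytope of dimension $n\ge3$. The first-order rigid realizations form a Zariski open subset of $\mathcal R$ that is dense in the usual topology. In particular, a generic point of each irreducible component of the Zariski closure of $\mathcal R$ is first-order rigid.
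\end{corollary}

\bigskip
\noindent{\bf Dihedral angles of hyperbolic polytopes.}
In spherical and hyperbolic geometry, polarity exchanges edge lengths with dihedral angles. The problem above then becomes Stoker's problem \cite{St}, whose hyperbolic form asks whether a compact convex polytope in $\H^n$ is determined by its combinatorics and its dihedral angles.

For $n=3$, the non-obtuse case is part of Andreev's theorem \cite{An}, and the case of trivalent vertices follows from the work of Rivin and Hodgson \cite{RH}. For arbitrary polyhedra in $\H^3$, the infinitesimal conjecture was proved by Mazzeo and Montcouquiol \cite{MM}, and the local one by Montcouquiol \cite{Mo} and Weiss \cite{We}. These proofs rest on a detailed analysis of $3$-dimensional cone-manifolds. For the Euclidean problem see Wang--Xie \cite{WX} and Winter \cite{Wi24,Wi26}. In the sphere the conjecture is false, as Schlenker \cite{Sc} showed using the Pogorelov map. Since vertex links are spherical polytopes, this rules out the obvious induction on dimension. Our second result removes the restriction $n=3$. We know of no earlier proof for $n\geq4$.

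\begin{theorem}\label{thm:stoker}
Let $P$ be a compact $n$-dimensional convex polytope in $\H^n$, $n\ge3$. Every first-order deformation of $P$ that preserves the combinatorics and the dihedral angles is an infinitesimal isometry of $\H^n$.
\end{theorem}

\begin{corollary}\label{cor:local}
Every polytope sufficiently close to $P$, with the same combinatorics and dihedral angles, is congruent to $P$. Up to congruence, only finitely many compact convex polytopes in $\H^n$ have given combinatorics and dihedral angles.
\end{corollary}

The proof of Theorem \ref{thm:main} also shows that failures of first-order rigidity in the other geometries are exceptional.

\begin{corollary}\label{cor:noneuc}
For $n\ge3$, almost every projective image of a compact convex polytope in $\mathbb S^n$ or $\H^n$ is first-order rigid with respect to its edge lengths. In $\mathbb S^n$ the same holds with respect to dihedral angles.
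\end{corollary}

\bigskip
\noindent{\bf Main ideas of the proof.}
The proof of Theorem \ref{thm:main} takes one tool, the Pogorelov map, from the work of Luo, Luo and Rao \cite{LLR}. They use it to move a rigidity problem for an unbounded convex set into another geometry, add the points at infinity, and apply a theorem about compact Euclidean convex bodies.

We use the linearized Pogorelov map, and we let the second geometry vary. The map preserves condition (a). It does not preserve condition (b), but it changes (b) algebraically. Hence it is enough to prove rigidity in a single flat geometry, of any signature. We choose a Minkowski geometry whose hyperplane at infinity cuts through $K$. In it, $K$ becomes a pair of unbounded convex sets with spacelike facets. With its points at infinity restored, this pair is polar to a compact Euclidean polytope. We show that every flex satisfies a quadratic identity involving the Hessian of the volume of the polar. The Lorentzian signature gives the two leading terms of this identity the same sign, so that both must vanish.

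Several ingredients are borrowed. The projective invariance of (a) is classical; see \cite{Iz09}. Changing the signature through the complex numbers is an idea of Gortler and Thurston \cite{GT}. The signature of the Hessian was found by Izmestiev \cite{Iz10} and applied to rigidity by Winter \cite{Wi24}. Lemma \ref{lem:variation} is a relative of the vector-valued Schl\"afli formula of \cite{PPW}.

Theorem \ref{thm:stoker} treats the same linear system for a nondegenerate Lorentzian geometry. Its proof follows the Bochner method of Koiso \cite{Ko}, Hodgson--Kerckhoff \cite{HK} and Mazzeo--Montcouquiol \cite{MM}. The new point is that no asymptotic analysis at the faces is needed. Convexity gives $H^1$ regularity, and preservation of the combinatorics gives a Lipschitz vector field. Together they justify the integration by parts in every dimension.

\bigskip
\noindent{\bf An open problem.}
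Theorem \ref{thm:stoker} and Corollary \ref{cor:local} do not prove the global Stoker conjecture. They leave the following question in higher dimensions.

\begin{problem}
For $n\geq4$, are two compact convex polytopes in $\H^n$ with the same combinatorics and dihedral angles congruent?
\end{problem}

\bigskip
\noindent{\bf Organization.}
Section \ref{sec:prelim} fixes notation. Section \ref{sec:pog} describes the Pogorelov map and reduces Theorem \ref{thm:main} to one geometry of our choice. Section \ref{sec:id} proves two identities, one for each theorem. The theorems and their corollaries are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

All polytopes are compact, convex and $n$-dimensional, and $n\ge3$. Spherical polytopes lie in an open hemisphere. A \emph{ridge} is a face of codimension two. Let $W=\R^{n+1}$, with coordinates $X_0,\dots,X_n$, and let $e=(1,0,\dots,0)$. A dot denotes the Euclidean product, and $\lan\cdot,\cdot\ran$ denotes the Minkowski product of signature $(-,+,\dots,+)$ on $W$.

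Let $K\subset\R^n$ have vertices $p_i$, $i\in I$, and put $N_i=(1,p_i)\in W$. We write $i\sim j$ if $i=j$ or $p_ip_j$ is an edge. For each facet $\sigma$, let $a_\sigma\in W^*$ be a nonzero covector with $a_\sigma(N_i)=0$ for all $i\in\sigma$. Velocities $\dot N_i\in W$ \emph{keep the facets flat} if there are $\dot a_\sigma\in W^*$ with
\begin{equation}\label{eq:flat}
\dot a_\sigma(N_i)+a_\sigma(\dot N_i)=0\qquad\text{for all } i\in\sigma .
\end{equation}
For $\dot N_i=(0,u_i)$, this is condition (b).

We use the hyperboloid model $\H^n=\{x\in W:\lan x,x\ran=-1,\ x_0>0\}$. A hyperbolic polytope is written $P=\{x\in\H^n:\lan x,N_i\ran\le0\text{ for all }i\}$, where now $N_i$ is the outward unit normal of the facet $F_i$. Its vertices are denoted by $x_\sigma$. The dihedral angle at a ridge $F_i\cap F_j$ has cosine $-\lan N_i,N_j\ran$. Hence a deformation as in Theorem \ref{thm:stoker} is a family $(\dot N_i,\dot x_\sigma)$ with $\lan\dot x_\sigma,x_\sigma\ran=0$ and
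\begin{align}
\lan\dot N_i,N_j\ran+\lan N_i,\dot N_j\ran&=0&&\text{if $i=j$ or $F_i\cap F_j$ is a ridge},\label{eq:angle}\\
\lan\dot N_i,x_\sigma\ran+\lan N_i,\dot x_\sigma\ran&=0&&\text{if }x_\sigma\in F_i.\label{eq:incid}
\end{align}

The next standard lemma turns first-order rigidity into local rigidity. It makes no assumption on the smoothness of the realization space.

\begin{lemma}\label{lem:local}
Let a Lie group $G$ act smoothly on a manifold $Y$, and let $\Psi\colon Y\to\R^k$ be smooth and invariant. If $\ker d\Psi_y$ is the tangent space to the orbit of $y$, then any two points near $y$ with the same image under $\Psi$ lie in one orbit.
\end{lemma}

\begin{proof}
Let $S$ be a submanifold through $y$ whose tangent space is complementary to that of the orbit. The action map $G\times S\to Y$ is a submersion at $(1,y)$, so every point near $y$ can be moved to a point of $S$ near $y$. The restriction $\Psi|_S$ is an immersion at $y$, so it is injective near $y$.
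\end{proof}

For us, $Y$ is the space of tuples of points and oriented hyperplanes, and $G$ is the isometry group. The map $\Psi$ records the edge lengths, or the dihedral angles, together with the signed distance from each vertex to the hyperplanes of its facets.

\section{Basic properties of the Pogorelov map}\label{sec:pog}

\subsection{The linearized map}
Write $x=(x_0,\mathbf x)\in W$. The Pogorelov map \cite{Po,LLR} is
\[
\Phi(x,y)=\Big(\frac{2\mathbf x}{x_0+y_0},\frac{2\mathbf y}{x_0+y_0}\Big).
\]
It sends $(x+t\dot x,\,x-t\dot x)$ to $(p+tu,\,p-tu)$, where $p=\mathbf x/x_0$ and $u=\dot{\mathbf x}/x_0$. So $u$ is obtained from $\dot x$ by forming the covector $\lan\dot x,\cdot\ran$, rescaling it, and converting it back into a vector with the Euclidean metric. To compare all geometries at once, we take the covector as the unknown.

\begin{definition}\label{def:flex}
A \emph{geometry} is a symmetric linear map $C\colon W^*\to W$. A \emph{$C$-flex} of $K$ is a family of covectors $\omega_i\in W^*$ such that
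\begin{equation}\label{eq:edge}
\omega_i(N_j)+\omega_j(N_i)=0\qquad\text{whenever }i\sim j,
\end{equation}
and such that the velocities $\dot N_i=C\omega_i$ keep the facets flat. It is \emph{trivial} if $\omega_i=\Omega N_i$ for a skew-symmetric map $\Omega\colon W\to W^*$. We say that $K$ is \emph{$C$-rigid} if all its $C$-flexes are trivial.
\end{definition}

Every family $\Omega N_i$ is a $C$-flex, with $\dot a_\sigma=-a_\sigma\circ C\Omega$. The definition is unchanged if each pair $(N_i,\omega_i)$ is multiplied by its own nonzero scalar, or if $C$ is rescaled. Condition \eqref{eq:edge} does not involve $C$; this is the length-preserving property of the Pogorelov map.

\begin{lemma}\label{lem:dictionary}
\begin{enumerate}[label=(\roman*)]
\item Let $C_0=\diag(0,1,\dots,1)$. Then $K$ is first-order rigid if and only if it is $C_0$-rigid.
\item Let $C$ be the inverse of the form defining $\mathbb S^n$ or $\H^n$, and suppose that $K$ represents a polytope in that space. Then $C$-rigidity is first-order rigidity with respect to edge lengths in that space.
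\item For $g\in\GL(W)$, the configuration $gK=(gN_i)$ is $C$-rigid if and only if $K$ is $g^{-1}Cg^{-T}$-rigid.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The condition $\omega_i(N_i)=0$ means that $\omega_i=(-u_i\cdot p_i,\,u_i)$ for some $u_i\in\R^n$. Then $\omega_i(N_j)=u_i\cdot(p_j-p_i)$ and $C_0\omega_i=(0,u_i)$, which gives (a) and (b). The flex is trivial exactly when $u_i=Sp_i+b$ with $S$ skew-symmetric.

(ii) Let $\eta=C^{-1}$ and normalize $\eta(N_i,N_i)=\pm1$. Then \eqref{eq:edge} says that $\eta(N_i,N_j)$ is stationary for $i\sim j$. The maps $C\Omega$ form the Lie algebra of $O(\eta)$.

(iii) Replace $\omega_i$ and $a_\sigma$ by $g^{-T}\omega_i$ and $g^{-T}a_\sigma$.
\end{proof}

\subsection{Changing the geometry}

\begin{proposition}\label{prop:transfer}
Suppose that $K$ is $C_*$-rigid for some geometry $C_*$ of rank $n$. Then for every geometry $C$ of rank $n$ or $n+1$, there is a nonzero polynomial $\Delta$ such that $gK$ is $C$-rigid whenever $g\in\GL(W)$ and $\Delta(g)\ne0$.
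\end{proposition}

\begin{proof}
Condition \eqref{eq:flat} says that $\sum_{i\in\sigma}\lambda_i\,a_\sigma(C\omega_i)=0$ for every linear relation $\sum_{i\in\sigma}\lambda_iN_i=0$. So the $C$-flexes form the kernel of a matrix in which each row is either constant or linear in $C$. The trivial flexes have dimension $\binom{n+1}2$, because the $N_i$ span $W$. Hence the rank of the matrix is at most $r=(n+1)|I|-\binom{n+1}2$, with equality exactly when $K$ is $C$-rigid.

Choose an $r\times r$ minor $\Delta_0$ with $\Delta_0(C_*)\ne0$. It is a homogeneous polynomial in $C$. Put $\Delta(g)=\Delta_0(hCh^T)$, where $h=\det(g)g^{-1}$ is the adjugate matrix. By Lemma \ref{lem:dictionary}(iii), it remains to show that $\Delta\not\equiv0$.

If $C$ has rank $n+1$, the matrices $g^{-1}Cg^{-T}$ fill an open set of symmetric matrices, and $\Delta_0$ cannot vanish on all of it. If $C$ has rank $n$, then $g^{-1}Cg^{-T}=C_*$ for some invertible \emph{complex} matrix $g$, since complex symmetric matrices of equal rank are congruent. Thus $\Delta$ is not the zero polynomial.
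\end{proof}

\section{Two identities}\label{sec:id}

\subsection{An identity on the polar polytope}\label{sec:polar}
Suppose that $0$ is an interior point of $K$, and let
\[
K^\circ=\{x\in\R^n:p_i\cdot x\le1\text{ for all }i\}.
\]
The facets $F_i$, ridges $F_{ij}=F_i\cap F_j$ and vertices $x_\sigma$ of $K^\circ$ correspond to the vertices, edges and facets of $K$. We take $a_\sigma=(1,-x_\sigma)$. Let $\mu_i$ be the volume measure of $F_i$ divided by $|p_i|$, and let $\mu_{ij}$ be the volume measure of $F_{ij}$ divided by $|p_i\wedge p_j|$. Put $A_i=\mu_i(F_i)$.

For an affine function $w$ on $\R^n$, we define a symmetric matrix $M^w$. For $i\ne j$, let $M^w_{ij}=\int_{F_{ij}}w\,d\mu_{ij}$ if $i\sim j$, and let $M^w_{ij}=0$ otherwise. By the divergence theorem on $F_i$, the vectors $\sum_{j\ne i}M^w_{ij}p_j$ and $A_i\nabla w$ have the same component tangent to $F_i$. We can therefore define $M^w_{ii}$ by
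\begin{equation}\label{eq:Mw}
\sum_jM^w_{ij}\,p_j=A_i\nabla w .
\end{equation}
The matrix $M^w$ is linear in $w$. We write $M$ for $w=1$, and $M_a$ for $w$ equal to the $a$-th coordinate function. Decomposing $F_i$ into cones from a point $y\in F_i$ gives $(n-1)A_i=\sum_jM_{ij}(1-p_j\cdot y)$. Together with \eqref{eq:Mw}, this yields
\begin{equation}\label{eq:equil}
\sum_jM_{ij}N_j=(n-1)A_i\,e .
\end{equation}

The matrix $M$ is the Hessian of the volume of $K^\circ$ with respect to parallel displacements of the facets. Let $\mathcal L\subset\R^I$ be the space of vectors $(b\cdot p_i)_{i\in I}$ with $b\in\R^n$. The following theorem rests on the second Minkowski inequality and its equality case.

\begin{theorem}[Izmestiev \cite{Iz10}]\label{thm:izm}
The matrix $M$ has exactly one positive eigenvalue, and its kernel is $\mathcal L$.
\end{theorem}

Let $\mathbf 1=(1,\dots,1)$ and $A^\perp=\{\alpha\in\R^I:\sum_iA_i\alpha_i=0\}$. By \eqref{eq:equil}, $M\mathbf 1=(n-1)A$ and $\mathbf 1^TM\mathbf 1>0$. It follows that
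\[
\|\alpha\|^2=-\alpha^TM\alpha
\]
defines a norm on $A^\perp/\mathcal L$. By \eqref{eq:Mw}, each $M_a$ maps $\mathcal L$ into $\R A$, so it induces a bilinear form on $A^\perp/\mathcal L$. Hence there is a constant $c$ such that
\begin{equation}\label{eq:cross}
|\alpha^TM_a\beta|\le c\,\|\alpha\|\,\|\beta\|\qquad\text{for all }\alpha,\beta\in A^\perp\text{ and all }a.
\end{equation}

We now differentiate \eqref{eq:equil}. Some care is needed, since a first-order deformation need not be tangent to a family of polytopes of the same combinatorial type.

\begin{lemma}\label{lem:variation}
Suppose that $\dot N_i=(\dot h_i,\dot p_i)$ keep the facets of $K$ flat. Let $\dot p^{\,a}\in\R^I$ be the vector of $a$-th coordinates of the $\dot p_i$, and put
\[
\dot A=M\dot h-\sum_{a=1}^nM_a\dot p^{\,a}.
\]
Then there is a symmetric matrix $\dot M$, with $\dot M_{ij}=0$ unless $i\sim j$, such that
\begin{equation}\label{eq:var}
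\sum_j\big(\dot M_{ij}N_j+M_{ij}\dot N_j\big)=(n-1)\dot A_i\,e\qquad\text{for all }i.
\end{equation}
\end{lemma}

\begin{proof}
After adding a multiple of $a_\sigma$, we may write $\dot a_\sigma=(0,-\dot x_\sigma)$ in \eqref{eq:flat}. Triangulate $K^\circ$ without new vertices, and let $\xi$ be the piecewise linear vector field with $\xi(x_\sigma)=\dot x_\sigma$. Then \eqref{eq:flat} says that
\begin{equation}\label{eq:xi}
p_i\cdot\xi=f_i\quad\text{on }F_i,\qquad\text{where }f_i(x)=\dot h_i-\dot p_i\cdot x.
\end{equation}

We compute modulo $t^2$, with $N_i(t)=N_i+t\dot N_i$ and $a_\sigma(t)=a_\sigma+t\dot a_\sigma$. Thus $a_\sigma(t)(e)=1$, and $a_\sigma(t)(N_i(t))=0$ if $x_\sigma\in F_i$. Orient $F_i$ as part of $\partial K^\circ$, and $F_{ij}$ as part of $\partial F_i$. For an oriented face $F$, let $[F]$ be the sum of $a_{\sigma_0}(t)\wedge\dots\wedge a_{\sigma_k}(t)$ over its positively oriented top-dimensional simplices $(x_{\sigma_0},\dots,x_{\sigma_k})$. Contraction with $e$ acts as the simplicial boundary operator, so
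\begin{equation}\label{eq:bdry}
\iota_e[F_i]=\sum_j[F_{ij}].
\end{equation}
Contraction with $N_i(t)$ annihilates $[F_i]$, and contraction with $N_i(t)$ or $N_j(t)$ annihilates $[F_{ij}]$. With $\Theta=(-1)^nX_0\wedge\dots\wedge X_n$, we can therefore write
\[
[F_i]=(n-1)!\,A_i(t)\,\iota_{N_i(t)}\Theta,\qquad
[F_{ij}]=(n-2)!\,M_{ij}(t)\,\iota_{N_j(t)}\iota_{N_i(t)}\Theta .
\]
Here $M_{ij}(t)=M_{ji}(t)$, since exchanging $i$ and $j$ reverses both the orientation and the order of the contractions. Contracting these formulas with $e$ shows that $A_i(0)=A_i$ and $M_{ij}(0)=M_{ij}$. It also shows that $A_i(t)p_i(t)$ is the vector area of $(\mathrm{id}+t\xi)(F_i)$, where $p_i(t)=p_i+t\dot p_i$.

By \eqref{eq:bdry}, the vector $(n-1)A_i(t)e-\sum_{j\ne i}M_{ij}(t)N_j(t)$ is a multiple of $N_i(t)$. Call the factor $M_{ii}(t)$. By \eqref{eq:equil}, $M_{ii}(0)=M_{ii}$. The coefficient of $t$ gives \eqref{eq:var}, with $\dot M=M'(0)$ and with $A_i'(0)$ in place of $\dot A_i$.

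It remains to compute $A_i'(0)$. By Stokes' theorem, the derivative of the vector area is a boundary integral:
\[
A_i'(0)\,p_i+A_i\dot p_i=\sum_{j\ne i}\int_{F_{ij}}\big((p_j\cdot\xi)\,p_i-(p_i\cdot\xi)\,p_j\big)\,d\mu_{ij}
=\sum_{j}\big(M^{f_j}_{ij}\,p_i-M^{f_i}_{ij}\,p_j\big).
\]
In the last sum we used \eqref{eq:xi} and included the term $j=i$, which is zero. By \eqref{eq:Mw}, $\sum_jM^{f_i}_{ij}p_j=-A_i\dot p_i$. Hence $A_i'(0)=\sum_jM_{ij}^{f_j}=\dot A_i$.
\end{proof}

\subsection{An identity on hyperbolic polytopes}\label{sec:bochner}
Let $P\subset\H^n$ be a polytope and let $Z\colon P\to\so$ be a map. For tangent vectors $T,X,Y$ at $x\in P$, define
\begin{align*}
V(X)&=\lan Zx,X\ran,& R(X,Y)&=\lan ZX,Y\ran,\\
\eps(X,Y)&=\lan(\partial_XZ)x,Y\ran,& \kappa(T,X,Y)&=\lan(\partial_TZ)X,Y\ran .
\end{align*}
The $1$-form $V$ and the $2$-form $R$ are arbitrary and determine $Z$. The map $Z$ is constant exactly when $\eps=0$ and $\kappa=0$.

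We use a local orthonormal frame $E_a$ and sum over repeated indices. Put $\tau_b=\kappa_{aab}$. The Gauss formula $\partial_XY=\nabla_XY+\lan X,Y\ran x$ gives
\begin{equation}\label{eq:epskappa}
\eps_{ab}=\nabla_aV_b-R_{ab},\qquad
\kappa_{cab}=\nabla_cR_{ab}-\delta_{ca}V_b+\delta_{cb}V_a,\qquad
\tau=-d^*R-(n-1)V .
\end{equation}
For a second map $Z'$, with tensors $\eps',\kappa',\tau'$, define
\begin{align*}
Q(Z,Z')&=(n-2)\big(\tr\eps\,\tr\eps'-\eps_{ab}\eps'_{ba}\big)+\tau_a\tau'_a-\kappa_{cab}\kappa'_{bac},\\
J_k&=\tfrac12\,\delta^{klm}_{abc}\,\kappa_{lab}\,\eps'_{mc},
\end{align*}
where $\delta^{klm}_{abc}$ is the generalized Kronecker symbol.

\begin{lemma}\label{lem:pointwise}
For smooth $Z$ and $Z'$, we have $\dv\tau=-(n-1)\tr\eps$ and $\dv J=Q(Z,Z')$.
\end{lemma}

\begin{proof}
Let $Z_{ka}$ be the Hessian of $Z$, which is symmetric in $k$ and $a$. By the Gauss formula,
\[
\nabla_k\eps_{ab}=\lan Z_{ka}x,E_b\ran+\kappa_{akb},\qquad
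\nabla_k\kappa_{cab}=\lan Z_{kc}E_a,E_b\ran+\delta_{ka}\eps_{cb}-\delta_{kb}\eps_{ca}.
\]
Contracting the second formula over $k=b$ and $c=a$ gives the first claim. In $\dv J$ the Hessian terms cancel by antisymmetry, which leaves
\[
\dv J=\delta^{klm}_{abc}\big(\delta_{ka}\,\eps_{lb}\,\eps'_{mc}+\tfrac12\kappa_{lab}\,\kappa'_{mkc}\big).
\]
Now substitute $\delta^{klm}_{kbc}=(n-2)\delta^{lm}_{bc}$ and $\frac12\delta^{klm}_{abc}\kappa_{lab}=\delta_{kc}\tau_m-\delta_{mc}\tau_k-\kappa_{ckm}$.
\end{proof}

Call $Z\in H^1(P;\so)$ \emph{admissible} if, for each $i$, the vector $ZN_i$ is constant on the facet $F_i$ in the sense of traces.

\begin{lemma}\label{lem:integrated}
Let $Z$ and $Z'$ be admissible.
\begin{enumerate}[label=(\roman*)]
\item For every $u\in C^\infty(P)$, we have $\int_P\lan\tau,du\ran=(n-1)\int_Pu\tr\eps$.
\item If $\eps'$ is bounded, then $\int_PQ(Z,Z')=0$.
\item If $Z'N_i=0$ on $F_i$ for every $i$, then $\int_PQ(Z,Z')=0$.
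\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma_2$ be the union of the ridges. We claim that for every Lipschitz function $\chi$ on $P$ that vanishes near $\Sigma_2$,
\begin{equation}\label{eq:weak}
\int_P\lan\tau,d\chi\ran=(n-1)\int_P\chi\tr\eps,\qquad
\int_P\chi\,Q(Z,Z')=-\int_P\lan J,d\chi\ran .
\end{equation}
By approximation, Lemma \ref{lem:pointwise} holds in the sense of distributions for $H^1$ maps on any open set. Using a partition of unity, we may therefore assume that $\chi$ is supported in a small ball that is centered on $F_i$ and meets no other facet. Subtracting constants from $Z$ and $Z'$ does not change \eqref{eq:weak}, so we may assume that $ZN_i=Z'N_i=0$ on $F_i$. Then the traces of $Z$ and $Z'$ commute with the reflection $r$ in $F_i$. The rule $Z(rx)=rZ(x)r$ extends $Z$ to an $H^1$ map on the whole ball, and similarly for $Z'$. All the associated tensors are invariant under $r$. Testing Lemma \ref{lem:pointwise} against the even extension of $\chi$ proves \eqref{eq:weak}.

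Let $\chi_k$ be the function $2+k^{-1}\log\dist(\cdot,\Sigma_2)$, truncated to take values in $[0,1]$. It vanishes near $\Sigma_2$, and $\chi_k\to1$ almost everywhere. Since $\Sigma_2$ has codimension two, $\|d\chi_k\|_{L^2}\to0$. Taking $\chi=u\chi_k$ in \eqref{eq:weak} proves (i). If $\eps'$ is bounded, then $J\in L^2$, and taking $\chi=\chi_k$ proves (ii).

If $Z'$ vanishes near $\Sigma_2$, then (iii) follows by choosing $\chi=1$ near the support of $Z'$. In general, fix a Euclidean norm on $\so$ and let $Z'_L=Z'\min(1,L/|Z'|)$. Then $Z'_L\to Z'$ in $H^1$ as $L\to\infty$. Since $Z'_L$ is bounded, $\chi_kZ'_L\to Z'_L$ in $H^1$ as $k\to\infty$. All these maps annihilate $N_i$ on $F_i$, and $\int_PQ$ is continuous on $H^1\times H^1$. This proves (iii).
\end{proof}

We also need a regularity theorem. Let $\phi$ be a differential form with $\phi,d^*\phi\in L^2$. It has \emph{vanishing normal trace} if $\int\lan\phi,d\psi\ran=\int\lan d^*\phi,\psi\ran$ for all forms $\psi$ that are smooth up to the boundary. For $\phi\in H^1$, this means that the contraction of $\phi$ with the normal vector vanishes on the boundary.

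\begin{theorem}[Mitrea \cite{Mi}; see also \cite{MTV}]\label{thm:gaffney}
Let $D\subset\R^n$ be a bounded Lipschitz domain satisfying a uniform exterior ball condition. If a form $\phi$ on $D$ has $\phi,d\phi,d^*\phi\in L^2$ and vanishing normal trace, then $\phi\in H^1$.
\end{theorem}

The theorem applies to the interior of $P$ with the hyperbolic metric. Indeed, in the Poincar\'e ball centered at an interior point of $P$, the supporting hyperplanes of $P$ bound exterior balls whose radii are bounded below. The hypotheses on $\phi$ and the conclusion are unaffected by a smooth conformal change of metric.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:stoker}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}
By Lemma \ref{lem:dictionary}(i) and Proposition \ref{prop:transfer}, it suffices to find one geometry of rank $n$ in which $K$ is rigid. We first choose its hyperplane at infinity.

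For a face $F$ of $K$, let $W_F\subset W$ be the span of the vectors $N_i$, $i\in F$. Call a linear hyperplane $H\subset W$ \emph{general} if it contains no $N_i$, and contains none of the lines $W_E\cap W_{E'}$, where $E\neq E'$ are edges of a common $2$-face. Only finitely many lines are to be avoided, so general hyperplanes are dense.

\begin{lemma}\label{lem:quadric}
Let $H$ be general. A quadratic form on $H$ that vanishes on $H\cap W_E$ for every edge $E$ is zero.
\end{lemma}

\begin{proof}
We show by induction on $k$ that the form vanishes on $H\cap W_F$ for every $k$-face $F$, ending with $F=K$. A nonzero quadratic form vanishes on at most two hyperplanes. So for $k\geq2$ it is enough to find three facets $F'$ of $F$ for which the hyperplanes $H\cap W_{F'}$ of $H\cap W_F$ are distinct. If $k=2$, any three edges will do, since $H$ is general. If $k\ge3$, take three facets of $F$ through one vertex $p_i$. Their spans $W_{F'}=(H\cap W_{F'})\oplus\R N_i$ are distinct, and hence so are their intersections with $H$.
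\end{proof}

Choose a general hyperplane $H$ that meets the interior of $K$. By Lemma \ref{lem:dictionary}(iii), we may change affine coordinates so that $0$ is an interior point of $K$ and $H=\{X_n=0\}$. We use the notation of Section \ref{sec:polar}, and we set
\[
C_s=\diag(-1,s,\dots,s,0),\qquad s>0 .
\]
This geometry has rank $n$. It is Minkowski space with $H$ as its hyperplane at infinity. The next proposition therefore completes the proof.

\begin{proposition}\label{prop:mink}
If $s(n-1)^3c^2\le1$, where $c$ is the constant in \eqref{eq:cross}, then $K$ is $C_s$-rigid.
\end{proposition}

\begin{proof}
Let $\omega_i=(-\alpha_i,\beta^1_i,\dots,\beta^n_i)$ be a $C_s$-flex. Its velocities are
\[
\dot N_i=C_s\omega_i=(\alpha_i,\,s\beta^1_i,\dots,s\beta_i^{n-1},\,0).
\]
By \eqref{eq:edge}, every symmetric matrix $S$ with $S_{ij}=0$ for $i\not\sim j$ satisfies
\begin{equation}\label{eq:stress}
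\sum_{i,j}S_{ij}\,\omega_i(N_j)=0 .
\end{equation}
Adding a trivial flex of the form $(-b\cdot p_i,\,b)$, we arrange that all $\beta^a$ lie in $A^\perp$. Taking $S=M$ in \eqref{eq:stress} and using \eqref{eq:equil}, we see that $\alpha\in A^\perp$ as well.

Next apply $\omega_i$ to \eqref{eq:var} and sum over $i$. The terms containing $\dot M$ cancel by \eqref{eq:stress}. With all sums over $a$ running from $1$ to $n-1$, we obtain
\[
-\alpha^TM\alpha+s\sum_a(\beta^a)^TM\beta^a=-(n-1)\,\alpha^T\dot A,
\qquad \dot A=M\alpha-s\sum_aM_a\beta^a .
\]
In terms of the norm on $A^\perp/\mathcal L$, this is the identity
\begin{equation}\label{eq:key}
(n-2)\|\alpha\|^2+s\sum_a\|\beta^a\|^2=-s(n-1)\sum_a\alpha^TM_a\beta^a .
\end{equation}
By \eqref{eq:cross} and the choice of $s$, the right side is at most
\[
\frac s2\sum_a\|\beta^a\|^2+\frac s2(n-1)^3c^2\|\alpha\|^2\le\frac s2\sum_a\|\beta^a\|^2+\frac12\|\alpha\|^2 .
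\]
Since $n\ge3$, it follows that $\alpha,\beta^1,\dots,\beta^{n-1}$ all lie in $\mathcal L$.

Therefore $\omega_i=BN_i+\gamma_iX_n$ for a linear map $B\colon W\to W^*$ and numbers $\gamma_i$. After subtracting a trivial flex, $B$ is symmetric, and we view it as a bilinear form. No $N_i$ lies in $H$, so we may rescale each pair $(N_i,\omega_i)$ to have $X_n(N_i)=1$. Then \eqref{eq:edge} reads
\[
\gamma_i=-B(N_i,N_i),\qquad 2B(N_i,N_j)+\gamma_i+\gamma_j=0\quad(i\sim j).
\]
Thus $B(N_i-N_j,N_i-N_j)=0$ for every edge $E=p_ip_j$. The vector $N_i-N_j$ spans $H\cap W_E$, so $B$ vanishes on $H\times H$ by Lemma \ref{lem:quadric}. Hence $B=X_n\otimes\lambda+\lambda\otimes X_n$ for some $\lambda\in W^*$, and $\gamma_i=-2\lambda(N_i)$. We conclude that
\[
\omega_i=X_n(N_i)\,\lambda-\lambda(N_i)\,X_n ,
\]
which is a trivial flex.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stoker}}
Let $(\dot N_i,\dot x_\sigma)$ satisfy \eqref{eq:angle} and \eqref{eq:incid}. We will find a constant $Z\in\so$ with $ZN_i=\dot N_i$ for all $i$. Then also $Zx_\sigma=\dot x_\sigma$, because the difference is orthogonal to $x_\sigma$ and to the normals of all facets through $x_\sigma$.

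We use the notation of Section \ref{sec:bochner}. At a point $x\in F_i$, the vector $ZN_i$ and the pair $(V(N_i),R(N_i,\cdot))$ determine each other.

\smallskip
\noindent\emph{Step 1. There is $Z_0\in H^1(P;\so)$ such that $Z_0N_i=\dot N_i$ on each $F_i$ and $\eps_0$ is bounded.}

By \eqref{eq:angle}, for each ridge $F_i\cap F_j$ there is a constant $Z_{ij}\in\so$ with $Z_{ij}N_i=\dot N_i$ and $Z_{ij}N_j=\dot N_j$. On $P$ define
\[
\psi_{ij}(x)=\min_{k\ne i,j}|\lan x,N_k\ran|,\qquad
\psi=\sum\psi_{ij},\qquad Z_1=\psi^{-1}\sum\psi_{ij}Z_{ij},
\]
where the sums run over the ridges. Let $\Sigma_3$ be the union of the faces of codimension three. A point outside $\Sigma_3$ lies on at most two facets, and if it lies on two, then they meet in a ridge. So $\psi>0$ outside $\Sigma_3$. In the Klein model, $\psi/x_0$ is a piecewise linear function, and hence $\psi\ge c_1\dist(\cdot,\Sigma_3)$ for some $c_1>0$.

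It follows that $Z_1$ is bounded and that $|dZ_1|\le c_2/\dist(\cdot,\Sigma_3)$. This bound is square integrable because $\Sigma_3$ has codimension three. Thus $Z_1\in H^1$. On $F_k$, the function $\psi_{ij}$ vanishes unless $k\in\{i,j\}$, so $Z_1N_k=\dot N_k$ there. Let $R_0$ be the $2$-form of $Z_1$.

Now triangulate $P$ without new vertices. Extend $x_\sigma\mapsto\dot x_\sigma$ to a map $\xi$ that is linear on the cone over each simplex, and put $V_0(X)=\lan\xi(x),X\ran$. This $1$-form is Lipschitz. By \eqref{eq:incid}, on $F_i$ we have
\[
V_0(N_i)=-\lan x,\dot N_i\ran=\lan Z_1x,N_i\ran .
\]
So the map $Z_0$ determined by $(V_0,R_0)$ satisfies $Z_0N_i=\dot N_i$ on $F_i$. The tensor $\eps_0=\nabla V_0-R_0$ is bounded.

\smallskip
\noindent\emph{Step 2. There is $Z\in H^1(P;\so)$ such that $ZN_i=\dot N_i$ on each $F_i$ and}
\begin{equation}\label{eq:gauge}
R=\tfrac12dV,\qquad\tau=0,\qquad d^*V=0 .
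\end{equation}

Consider the Hilbert space of $1$-forms $\phi$ on $P$ with $\phi,d\phi\in L^2$. By the Riesz representation theorem, it contains a form $V$ such that, for all $\phi$ in the space,
\begin{equation}\label{eq:proca}
\int_P\tfrac12\lan dV,d\phi\ran+(n-1)\lan V,\phi\ran=\int_P\lan R_0,d\phi\ran-\lan d^*R_0,\phi\ran .
\end{equation}
Put $R=\frac12dV$. Equation \eqref{eq:proca} says that $d^*R=-(n-1)V$ and that $R-R_0$ has vanishing normal trace. Moreover, $d(R-R_0)=-dR_0\in L^2$. By Theorem \ref{thm:gaffney}, $R\in H^1$, and $R(N_i,\cdot)=R_0(N_i,\cdot)$ on $F_i$.

Next take $\phi=du$ in \eqref{eq:proca}, with $u\in C^\infty(P)$. By \eqref{eq:epskappa} and Lemma \ref{lem:integrated}(i),
\[
(n-1)\int_P\lan V-V_0,du\ran=\int_P\lan\tau_0,du\ran=(n-1)\int_Pu\tr\eps_0=-(n-1)\int_Pu\,d^*V_0 .
\]
Hence $d^*V=0$, and $V-V_0$ has vanishing normal trace. Since $d(V-V_0)\in L^2$, Theorem \ref{thm:gaffney} gives $V\in H^1$ and $V(N_i)=V_0(N_i)$ on $F_i$. The map $Z$ determined by $(V,R)$ has the required boundary values, and $\tau=0$ by \eqref{eq:epskappa}.

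\smallskip
\noindent\emph{Step 3. The map $Z$ is constant.}

By parts (ii) and (iii) of Lemma \ref{lem:integrated},
\[
\int_PQ(Z,Z)=\int_PQ(Z,Z_0)+\int_PQ(Z,Z-Z_0)=0 .
\]
By \eqref{eq:epskappa} and \eqref{eq:gauge}, the tensor $\eps$ is symmetric and trace-free. Since $dR=0$, we also have $\kappa_{cab}+\kappa_{abc}+\kappa_{bca}=0$. Contracting this with $\kappa_{cab}$ gives $\kappa_{cab}\kappa_{bac}=\frac12\kappa_{cab}\kappa_{cab}$. Therefore
\[
Q(Z,Z)=-(n-2)\,\eps_{ab}\eps_{ab}-\tfrac12\,\kappa_{cab}\kappa_{cab}.
\]
As $n\ge3$, both $\eps$ and $\kappa$ vanish. So $Z$ is constant, and $ZN_i=\dot N_i$ for all $i$. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
We regard a realization as a tuple $(p_i,a_\sigma)$. Conditions (a) and \eqref{eq:flat} form a linear system in $(u_i,\dot a_\sigma)$ whose coefficients are polynomials in this tuple. The trivial solutions come from isometries and from rescaling the $a_\sigma$, and their dimension is constant on $\mathcal R$. So the realizations that are not first-order rigid are cut out by minors of the system. Theorem \ref{thm:main}, applied with $g$ close to the identity, shows that the complement of this set is dense in $\mathcal R$. A dense subset of $\mathcal R$ is Zariski dense in the Zariski closure of $\mathcal R$. Hence the minors do not all vanish on any irreducible component.
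\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
The first statement follows from Theorem \ref{thm:stoker} and Lemma \ref{lem:local}. For the second, a polytope with labelled facets is determined up to congruence by its Gram matrix $(\lan N_i,N_j\ran)$. Polytopes with close Gram matrices are close after an isometry. The Gram matrices of the polytopes with given combinatorics and dihedral angles form a semialgebraic set, which is discrete by the first statement. Such a set is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:noneuc}]
Section \ref{sec:proofmain} provides a geometry of rank $n$ in which the polytope is rigid. Apply Proposition \ref{prop:transfer} with $C$ of rank $n+1$, together with Lemma \ref{lem:dictionary}(ii). In $\mathbb S^n$, the exterior dihedral angles of a polytope $K$ are the edge lengths of its polar $K^*$, and $(gK)^*=g^{-T}K^*$. So the statement about angles follows from the statement about lengths.
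\end{proof}

\end{document}
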